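\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\T}{\mathcal T}
\newcommand{\En}{\mathcal E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Exact exponents for first passage percolation on the exponential of a long-range correlated Gaussian field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an isotropic Gaussian field $h$ on $\R^d$, $d\ge2$, whose covariance decays like $|x|^{-\alpha}$, and we give each curve the weight $\int\e^{\gamma h}\,ds$. Let $0<\alpha<1$ and let $\gamma>0$ be arbitrary. We show that the geodesic between two points at distance $n$ wanders on the scale $n^{3/(3+\alpha)}$, and that its expected weight exceeds the linear term by order $n^{(3-\alpha)/(3+\alpha)}$. Both estimates are sharp up to constant factors. The weight satisfies a central limit theorem on the scale $n^{1-\alpha/2}$. For $\alpha=1$, which includes the mollified three-dimensional Gaussian free field, we show that the wandering exponent is $3/4$ and the fluctuation exponent is $1/2$.
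\end{abstract}

\section{Introduction}
Let $d\ge2$ and $0<\alpha\le1$. Let $h$ be a continuous centered Gaussian field on $\R^d$ with $\E h(x)h(y)=K(|x-y|)$. We assume that $x\mapsto K(|x|)$ is twice continuously differentiable on $\R^d$ and that, as $r\to\infty$,
\begin{equation}\label{eq-assumption}
K(r)\to0\quad\text{and}\quad K''(r)\sim\alpha(\alpha+1)r^{-\alpha-2}.
\end{equation}
Integration gives $K'(r)\sim-\alpha r^{-\alpha-1}$ and $K(r)\sim r^{-\alpha}$. One example is $K(r)=(1+r^2)^{-\alpha/2}$. Another, with $d=3$ and $\alpha=1$, is the Gaussian free field (GFF) convolved with a smooth, radial, compactly supported probability density. In that case $K(r)=1/r$ for large $r$, after normalization.

For a fixed $\gamma>0$ we define the first passage percolation (FPP) distance
$$D(x,y)=\inf_\pi\int_\pi\e^{\gamma h}\,ds,$$
where $\pi$ ranges over all rectifiable curves from $x$ to $y$. Almost surely $|h(x)|=O(\sqrt{\log|x|})$ at infinity, so the infimum is attained. For real $n>0$ write $D_n=D(0,ne_1)$. Choose a geodesic from $0$ to $ne_1$ by any measurable rule, and let $W_n$ be the largest distance of a point on it from the segment $[0,ne_1]$. By subadditivity, $\mu=\lim_n\E D_n/n=\inf_n\E D_n/n$ exists, and we will see that $\mu>0$. Finally, we set
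\begin{equation}\label{eq-def-R}
I(x,y)=\int_{[x,y]}h\,ds,\qquad R(x,y)=D(x,y)-\mu|x-y|-\gamma\mu I(x,y).
\end{equation}

\begin{theorem}\label{thm-main}
Let $0<\alpha<1$, and put $\zeta=\frac3{3+\alpha}$ and $\chi=2\zeta-1=\frac{3-\alpha}{3+\alpha}$. The following hold for all $d\ge2$ and $\gamma>0$.
\begin{enumerate}[(a)]
\item $\|W_n\|_p=O(n^\zeta)$ for every $p<\infty$, and $\lim_{t\downarrow0}\limsup_{n\to\infty}\P(W_n\le tn^\zeta)=0$.
\item $\|R(0,ne_1)\|_p=O(n^\chi)$ for every $p<\infty$. There are $c,C>0$ such that, for all large $n$,
$$cn^\chi\le\E D_n-\mu n\le Cn^\chi.$$
\item $n^{\alpha/2-1}(D_n-\mu n)$ converges in law, and with all moments, to a centered Gaussian variable of variance $\frac{2\gamma^2\mu^2}{(1-\alpha)(2-\alpha)}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-gff}
Let $\alpha=1$; for instance, let $h$ be the mollified GFF in $\R^3$. For all $\gamma>0$ and $\epsilon>0$,
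$$\P\big(n^{3/4-\epsilon}\le W_n\le n^{3/4+\epsilon}\big)\to1,\qquad \Var D_n=n^{1+o(1)},\qquad \E D_n-\mu n=n^{1/2+o(1)}.$$
\end{theorem}

\begin{remark}
For $\alpha<1$ the standard deviation of $D_n$ has exponent $1-\alpha/2$, which is strictly larger than $2\zeta-1$. So the KPZ scaling relation fails in its usual form. It holds for the remainder $R$, which is what is left after one explicit Gaussian term is removed.
\end{remark}

\subsection{A brief account of background and related work}
Ding and Goswami \cite{DG15} asked how strong correlations change the behavior of FPP. They showed that the distance exponent for the exponential of a planar branching random walk is below $1$ when $\gamma$ is small, and they later treated the planar GFF \cite{DG19}. Those fields are log-correlated, which corresponds to $\alpha=0$. That line of work led to the Liouville quantum gravity metric \cite{DDDF,GM}, whose exponent is still unknown for general $\gamma$; see \cite{Imp} for recent bounds.

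At the other end lies FPP with independent weights \cite{ADH}. There the scaling relation is known conditionally \cite{Cha}, but the exponents are not. For a rotationally invariant model, Howard and Newman \cite{HN} bounded them above by $1/2$ and $3/4$. See \cite{BSS26} for a recent improvement of the variance bound in the plane.

Our theorems cover the range between these two ends in which the covariance is not integrable along lines. The value $3/(3+\alpha)$ agrees with the physics prediction for directed polymers in correlated noise \cite{MHKZ}. The closest rigorous results that we know are the following.
\begin{itemize}
\item Lacoin \cite{Lac} bounded the wandering exponent of Brownian motion crossing a field of Poissonian traps with heavy-tailed radii. His upper and lower exponents agree for special values of the parameters.
\item Dembin, Elboim and Peled \cite{DEP} determined the fluctuations of minimal surfaces, including directed paths, in a fractional Brownian environment. With Hurst parameter $(1-\alpha)/2$, their exponent for paths is our $\zeta$. Their energy is linear in the disorder and has an exact shear symmetry. Our model has neither property.
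\item Andres and Pr\'evost \cite{AP} studied positivity of the time constant for lattice FPP with long-range correlations, including weights built from the GFF in $d\ge3$.
\item Brito and Hoffman \cite{BH} constructed special ergodic weights whose exponents can be computed and violate the scaling relation.
\end{itemize}
We know of no earlier determination of the wandering exponent for undirected FPP in a Gaussian medium.

We use isotropy throughout, so we do not treat lattice models. We do not identify a scaling limit of the geodesic, and we do not determine the exponents for $\alpha=0$ or $\alpha>1$.

\subsection{Main ideas of the proof}
Displacing a path of length $n$ sideways by $w$ costs about $w^2/n$, and it changes the integral of $h$ by about $\sqrt{nw^{1-\alpha}}$. These balance at $w=n^\zeta$. The classical comparison of curvature with fluctuations \cite{NP} does not reach this value, since the fluctuations of $D_n$ are too large. Most of them come from long waves of $h$, which affect all competing paths equally. We therefore work with $R$.

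The exponential form of the weights is what makes this possible. The gradient of $D$ with respect to $h$ is $\gamma$ times the weighted length measure of the geodesic, and the distribution function of this measure is itself a passage time. Hence the gradient of $R$ is a signed measure that nearly cancels in a thin tube. This gives a loop of estimates. A bound on $R$ confines the geodesic. Confinement makes the gradient small, and a small gradient improves the bound on $R$. We show that one pass around the loop turns a bound $\Lambda n^\chi$ into $C\Lambda^{7/8}n^\chi$. Iteration then yields both the exponent and a bounded prefactor.

Two ingredients of the loop are borrowed. The mean is controlled by a doubling argument, as in \cite{Ale,HN}. We pass from fixed endpoints to arbitrary ones by shortening and extending segments, as in \cite{BSS14}.

For the lower bounds we choose the better of two routes, in the spirit of the switching in \cite{DG15}. The gain is detected by a Gaussian test function; perturbative arguments of this kind appear in \cite{LNP,Lac,DEP}. A geodesic confined to a narrow tube forfeits this gain many times over, which is incompatible with the upper bound.

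\medskip
\noindent{\bf Notation convention.} We fix $a\in(0,1)$ as follows. If $\alpha<1$ then $a=\alpha$. If $\alpha=1$ then $a\in[19/20,1)$ is arbitrary. We put $\delta=\alpha-a$. \emph{From now on $\zeta=3/(3+a)$ and $\chi=2\zeta-1$.} Then
$$\tfrac12<\chi<1-\tfrac a2<1-\tfrac a3<\zeta<1,\qquad 1+\zeta(1-a)=2\chi.$$
Constants $c,C>0$ may depend on $d,\gamma,K,a$, and on the moment orders and small exponents in use. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-q})$ for every $q$.

We write $x=(x_1,x_\perp)$, $K(x)=K(|x|)$ and $\T(n,w)=\{x:|x_1|\le n,\ |x_\perp|\le w\}$. We set
$$A(n)=\E R(0,ne_1)=\E D_n-\mu n.$$
The function $A$ is subadditive, and $0\le A(n)\le Cn$. For three points we put
$$\Delta(x,z,y)=|x-z|+|z-y|-|x-y|,\qquad J(x,z,y)=I(x,z)+I(z,y)-I(x,y).$$
The triangle inequality for $D$ becomes
\begin{equation}\label{eq-triangle}
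R(x,y)\le R(x,z)+R(z,y)+\mu\Delta(x,z,y)+\gamma\mu J(x,z,y),
\end{equation}
with equality when $z$ lies on a geodesic from $x$ to $y$. Elementary geometry gives
\begin{equation}\label{eq-defect}
\Delta(0,z,ne_1)\ge\min(w,w^2/n)\quad\text{if $z$ is at distance $w$ from }[0,ne_1].
\end{equation}
We often use that a maximum of $k$ random variables has $L^p$ norm at most $k^{1/p}$ times the largest of their norms.

\section{Preliminaries}
\subsection{Line integrals in a thin tube}
For signed measures put $\En(\nu,\nu')=\iint K(x-y)\,\nu(dx)\nu'(dy)$ and $\En(\nu)=\En(\nu,\nu)$. If $\nu$ is deterministic, $\En(\nu)$ is the variance of $h(\nu)=\int h\,d\nu$. By \eqref{eq-assumption},
\begin{equation}\label{eq-K}
|\nabla^jK(x)|\le C(1+|x|)^{-a-j},\qquad j=0,1,2.
\end{equation}
In particular, if $|\kappa|(B(x,s))\le M\min(s+u,w)$ for all $s>0$, then
\begin{equation}\label{eq-potential}
\int|K(x-y)|\,|\kappa|(dy)\le CM\int_0^\infty\frac{\min(s+u,w)}{(1+s)^{1+a}}\,ds\le CM(w^{1-a}+u).
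\end{equation}

\begin{lemma}\label{lem-energy}
Let $0<w\le n$ and $0\le u\le w$. Let $\nu$ be a signed measure on $\T(n,w)$ such that, for all $x$, $s>0$ and $t$,
\begin{equation}\label{eq-conditions}
|\nu|(B(x,s))\le M(s+u),\qquad|\nu(\{x_1\le t\})|\le Mw.
\end{equation}
Then $\En(\nu)\le CM^2n(w^{1-a}+u)$.
\end{lemma}
\begin{proof}
Take $t_0<\dots<t_k$ spaced by $w$, with $t_0<-n$, $t_k\ge n$ and $k\le Cn/w$. Let $\nu_i$ be the restriction of $\nu$ to $\{t_{i-1}<x_1\le t_i\}$. Let $\omega_i$ be the uniform probability measure on $[t_{i-1}e_1,t_ie_1]$, and let $F_i=\nu(\{x_1\le t_i\})$, so that $F_0=0$. Then
$$\nu=F_k\omega_k+\sum_{i=1}^k\kappa_i,\qquad\kappa_i=\nu_i+F_{i-1}\omega_{i-1}-F_i\omega_i.$$
Each $\kappa_i$ has total mass zero, is supported in $B(t_ie_1,3w)$, and satisfies $|\kappa_i|(B(x,s))\le CM\min(s+u,w)$. By \eqref{eq-potential},
$$|\En(\kappa_i,\kappa_j)|\le CM^2w(w^{1-a}+u)\quad\text{for all }i,j,$$
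and the same bound holds for $\En(F_k\omega_k)$. For $|i-j|\ge10$, we use the vanishing of both masses and \eqref{eq-K} with two derivatives. This gives
$$|\En(\kappa_i,\kappa_j)|\le C(Mw)^2w^2(w|i-j|)^{-a-2}.$$
Summing over $i,j$ proves the lemma, since $\En^{1/2}$ is a seminorm.
\end{proof}

Let $\mathcal L_{x,y}$ be length measure on $[x,y]$. Suppose $|x-x'|,|y-y'|\le w$. Take the line through $x,y$ as the axis. Any subsegment of $[x',y']$ is longer than its projection on this axis by at most $2w$. So $\mathcal L_{x,y}-\mathcal L_{x',y'}$ satisfies \eqref{eq-conditions} with $u=0$ and $M=C$, and
\begin{equation}\label{eq-two-lines}
\|I(x,y)-I(x',y')\|_2^2\le C(|x-y|+w)w^{1-a}.
\end{equation}
In particular $\|I(x,y)\|_2\le C|x-y|^{1-a/2}$. We need a uniform version. Define
$$J^*(n,w)=\sup\{|J(x,z,y)|:x,y,z\in\T(n,w),\ \mathrm{dist}(z,[x,y])\le w\}.$$

\begin{lemma}\label{lem-J}
For $0<w\le n$ and $p\ge2$ we have $\|J^*(n,w)\|_p\le C\sqrt{nw^{1-a}}$.
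\end{lemma}
\begin{proof}
Put $\rho^2=nw^{1-a}$, $\bar x=x_1e_1$ and $X(x,y)=I(x,y)-I(\bar x,\bar y)$. Then
$$J(x,z,y)=X(x,z)+X(z,y)-X(x,y)+J(\bar x,\bar z,\bar y).$$
The last term is zero or twice the integral of $h$ over an axis interval of length at most $w$. Such an interval lies in one of $Cn/w$ fixed intervals of length $2w$. For each of these, Kolmogorov's criterion bounds the $L^p$ norm of the supremum over subintervals by $Cw^{1-a/2}$. Thus the last term contributes at most $C(n/w)^{1/p}w^{1-a/2}\le C\rho$.

It remains to bound $\sup|X|$. For $x,y\in\T(2n,2w)$, \eqref{eq-two-lines} gives
\begin{equation}\label{eq-X}
\|X(x,y)\|_2^2\le C(|x_1-y_1|+w)w^{1-a}.
\end{equation}
Let $\eta\le1/100$. Suppose that $x',y'$ differ from $x,y$ by at most $\eta n$ in the first coordinate and $\eta w$ in the transversal part, and that all four points are in $\T(n,w)$. We claim that
\begin{equation}\label{eq-increment}
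\|X(x,y)-X(x',y')\|_2^2\le C\eta^{(1-a)/2}\rho^2.
\end{equation}
If $w\ge\sqrt\eta\,n$, the endpoints move by at most $2\sqrt\eta\,w$, and \eqref{eq-two-lines} applies to both terms of $X$. So assume $w<\sqrt\eta\,n$. If also $|x_1-y_1|\le\sqrt\eta\,n$, apply \eqref{eq-X} to the two pairs separately.

In the remaining case, let $x'',y''$ be the points on the line through $x,y$ with first coordinates $x_1',y_1'$. This line has slope at most $2w/(\sqrt\eta\,n)$, so $|x''-x'|,|y''-y'|\le3\sqrt\eta\,w$. Hence \eqref{eq-two-lines} bounds $X(x'',y'')-X(x',y')=I(x'',y'')-I(x',y')$. Also $X(x,y)-X(x'',y'')=\pm X(x,x'')\pm X(y,y'')$, which is bounded by \eqref{eq-X}. This proves \eqref{eq-increment}.

By \eqref{eq-X} and \eqref{eq-increment}, the covering numbers of $X/\rho$ in its $L^2$ metric are polynomial, uniformly in $n$ and $w$. Dudley's bound and Gaussian concentration give $\|\sup|X|\|_p\le C\rho$.
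\end{proof}

Note that $I(z,z')=\frac12J(z',z,z')$ and $I(x,z)-I(x,z')=J(x,z,z')-I(z,z')$. Therefore
\begin{equation}\label{eq-move}
|I(x,z)-I(x,z')|\le2J^*(n,w)\quad\text{if }x,z,z'\in\T(n,w)\text{ and }|z-z'|\le w.
\end{equation}

\subsection{The gradient of the distance and a first estimate}
For a curve $\pi$, let $\sigma_\pi$ be the measure $\e^{\gamma h}ds$ on $\pi$. Let $\mathcal H$ be the Cameron--Martin space of $h$. Thus $\|K*\kappa\|_{\mathcal H}^2=\En(\kappa)$ and $\|f\|_\infty\le\sqrt{K(0)}\|f\|_{\mathcal H}$. We use three standard facts \cite[Chapter 5]{Bog}, \cite{Pis}.
\begin{itemize}
\item A measurable function that is Lipschitz along $\mathcal H$ is almost surely differentiable along $\mathcal H$, and belongs to every Gaussian Sobolev space $W^{1,p}$.
\item For $F\in W^{1,p}$ and $p\ge2$, $\|F-\E F\|_p\le C_p\big\|\|\nabla F\|_{\mathcal H}\big\|_p$.
\item For $F\in W^{1,2}$, $\Cov(F,h(\kappa))=\E\langle\nabla F,K*\kappa\rangle_{\mathcal H}$.
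\end{itemize}

\begin{lemma}\label{lem-gradient}
Let $\pi_i$ be a geodesic from $x_i$ to $y_i$ for $i\le k$. Let $\kappa$ be a deterministic, compactly supported signed measure, and let $F=\sum_iD(x_i,y_i)-\gamma h(\kappa)$. Then, with $C$ independent of $k$,
$$\|F-\E F\|_p\le C\Big\|\En\Big(\sum_i\sigma_{\pi_i}-\kappa\Big)^{1/2}\Big\|_p,\qquad\Cov(D(x_1,y_1),h(\kappa))=\gamma\,\E\int K*\kappa\,d\sigma_{\pi_1}.$$
\end{lemma}
\begin{proof}
Adding $f$ to $h$ changes $\log D(x,y)$ by at most $\gamma\|f\|_\infty$. So $\log D(x,y)$ is Lipschitz along $\mathcal H$, and $D(x,y)\in W^{1,p}$ for all $p$. Let $\pi$ be any geodesic for $h$. The distance for the field $h+tf$ is at most $\int\e^{\gamma tf}d\sigma_\pi$, with equality at $t=0$. At a point of differentiability, the derivative in direction $f$ is therefore $\gamma\int f\,d\sigma_\pi$. Thus $\nabla D(x,y)=\gamma K*\sigma_\pi$, and the two facts above apply.
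\end{proof}

We always have $\En(\nu)\le K(0)|\nu|(\R^d)^2$ and $\|D(x,y)\|_p\le C|x-y|$. So, in applying Lemma~\ref{lem-gradient}, the complement of an event of overwhelming probability contributes only $O(1)$.

\begin{lemma}\label{lem-apriori}
We have $\mu>0$. For every $\epsilon>0$, w.o.p.
\begin{equation}\label{eq-apriori}
\big|D(x,y)-\mu|x-y|\big|\le n^\epsilon(1+|x-y|)^{1-a/2}\quad\text{for all }x,y\in B(0,n).
\end{equation}
\end{lemma}
\begin{proof}
Let $\epsilon<a/4$. W.o.p.\ $n^{-\epsilon}\le\e^{\gamma h}\le n^\epsilon$ on $B(0,n^2)$. On this event and for large $n$, we have $n^{1-\epsilon}\le D_n\le n^{1+\epsilon}$, and a geodesic $\pi$ from $0$ to $ne_1$ stays in $B(0,n^2)$. The part of $\pi$ between its first and last visits to a ball weighs no more than the corresponding chord. Hence $\sigma_\pi(B(x,s))\le n^\epsilon\min(2s,n)$. By \eqref{eq-potential}, $\En(\sigma_\pi)\le Cn^{2-a+2\epsilon}$. Lemma~\ref{lem-gradient} gives
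$$\|D_n-\E D_n\|_p\le Cn^{1-a/2+\epsilon}\quad\text{for all }p\text{ and }n\ge1.$$

Now apply Markov's inequality with large $p$ and a union bound over pairs of lattice points. Rounding the endpoints changes $D$ by at most $Cn^\epsilon$ w.o.p., and it changes its mean by at most $C$. Since $\epsilon$ is arbitrary, we obtain \eqref{eq-apriori} with $\E D_{|x-y|}$ in place of $\mu|x-y|$.

A curve from $0$ to $2ne_1$ crosses the two disjoint open balls of radius $n$ about its endpoints. Therefore
$$D_{2n}\ge\min_{|z|=n}D(0,z)+\min_{|z'-2ne_1|=n}D(z',2ne_1),$$
and so $\E D_{2n}\ge2\E D_n-Cn^{1-a/2+\epsilon}$. Divide by $2n$ and sum along $n,2n,4n,\dots$ to get $A(n)\le Cn^{1-a/2+\epsilon}$. This proves \eqref{eq-apriori}. Since $\E D_n\ge\frac12n^{1-\epsilon}$ for large $n$, it also forces $\mu>0$.
\end{proof}

\begin{lemma}\label{lem-geodesic}
Let $n\ge1$, let $\pi$ be the geodesic from $0$ to $ne_1$, and let $\nu=\sigma_\pi-\mu\mathcal L_{0,ne_1}$.
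\begin{enumerate}[(i)]
\item $\P(W_n\ge w)\le C_qw^{-q}$ for all $q$ and all $w\ge n/2$.
\item W.o.p.\ $W_n\le n$, and $\nu$ satisfies \eqref{eq-conditions} with $M=C$, $w=W_n\vee n^\zeta$ and $u=n^{\zeta(1-a)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $W_n\ge w$, some $z\in\pi$ is at distance exactly $w$ from $[0,ne_1]$. It has $\Delta(0,z,ne_1)\ge w/2$ by \eqref{eq-defect}. For large $w$ this is incompatible with \eqref{eq-apriori} in $B(0,3w)$, which proves (i).

For (ii), assume $W_n\le n$ and \eqref{eq-apriori} in $B(0,2n)$. Take $\epsilon$ so small that $n^{2\epsilon/a}\le u$ and $1-a/2+\epsilon\le\zeta$. By Young's inequality, $D(y,y')\le C(|y-y'|+u)$ for all $y,y'\in\pi$. Applied to the first and last visits of $\pi$ to a ball, this gives the first condition in \eqref{eq-conditions}.

For $0\le t\le n$, let $z,z'$ be the first and last points of $\pi$ on $\{x_1=t\}$. Then
$$D(0,z)\le\sigma_\pi(\{x_1\le t\})\le D(0,z').$$
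Both bounds equal $\mu t+O(w)$ by \eqref{eq-apriori}. For $t\notin[0,n]$ the second condition follows by monotonicity, since $\sigma_\pi$ has total mass $\mu n+O(w)$.
\end{proof}

\section{Inductive bounds for the remainder}
\subsection{The induction hypothesis}
Fix $p\ge16d$, and define
$$R^*(n,w)=\sup\{|R(x,y)|:x,y\in\T(n,w),\ |x-y|\le n\}.$$
Let $\theta_0=1-a/3-\chi>0$. For $L\ge1$ and $0\le\theta\le\theta_0$, put $\Lambda(n)=L(1\vee n)^\theta$. We say that $\mathbf H(L,\theta)$ holds if
\begin{equation}\label{eq-H}
\|R^*(n,\lambda n^\zeta)\|_p\le\Lambda(n)\,\lambda^{1/8}n^\chi\quad\text{for all }n>0\text{ and }\lambda\ge1.
\end{equation}
In particular, this implies $A(n)\le\Lambda(n)n^\chi$.

Suppose $n\le1$. Each pair in the supremum lies in one of $C\lambda^d$ balls of radius $2$, and there $|R|\le Cn\sup(1+|h|+\e^{\gamma h})$. So, without any hypothesis,
\begin{equation}\label{eq-small}
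\|R^*(n,\lambda n^\zeta)\|_p\le C\lambda^{1/8}n^\chi\quad\text{for }n\le1.
\end{equation}
For $n\ge1$, each pair lies in one of $C\lambda^d$ balls of radius $2n$. On such a ball, $\sup|R|$ has $L^p$ norm at most $Cn^{1-a/3}$. This follows from Lemma~\ref{lem-apriori}, Lemma~\ref{lem-J}, and the crude bound $D\le4n\sup\e^{\gamma h}$ on the exceptional event. Hence $\mathbf H(L,\theta_0)$ holds for some $L$.

\begin{proposition}\label{prop-induction}
There is a constant $C_0\ge1$, independent of $L$ and $\theta$, such that $\mathbf H(L,\theta)$ implies $\mathbf H(C_0L^{7/8},7\theta/8)$.
\end{proposition}

\subsection{The induction step}
Throughout this subsection we assume $\mathbf H(L,\theta)$. No constant depends on $L$ or $\theta$. We begin with fixed endpoints.

\begin{lemma}\label{lem-fixed}
For $n\ge1$,
$$\|W_n\|_p\le C\Lambda(n)^{2/3}n^\zeta,\qquad\|R(0,ne_1)-A(n)\|_p\le C\Lambda(n)^{1/2}n^\chi.$$
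\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda(n)$. Let $\lambda\ge1$ and $w=\lambda n^\zeta$, and suppose first that $w\le n$. If $W_n\ge w$, the geodesic contains a point $z$ at distance $w$ from the segment. Equality in \eqref{eq-triangle}, together with \eqref{eq-defect}, gives
$$\mu\lambda^2n^\chi=\mu w^2/n\le3R^*(2n,w)+\gamma\mu J^*(2n,w).$$
By \eqref{eq-H} and Lemma~\ref{lem-J}, the right side has $L^p$ norm at most $C\Lambda\lambda^{1/2}n^\chi$. Thus
$$\P(W_n\ge\lambda n^\zeta)\le C\Lambda^p\lambda^{-3p/2}.$$
For $w>n$ the same bound follows from Lemma~\ref{lem-geodesic}(i). Integrating this tail proves the first claim.

By Lemmas~\ref{lem-geodesic}(ii) and \ref{lem-energy}, w.o.p.\ $\En(\sigma_\pi-\mu\mathcal L_{0,ne_1})\le Cn(W_n\vee n^\zeta)^{1-a}$. Lemma~\ref{lem-gradient} now gives
$$\|R(0,ne_1)-A(n)\|_p\le C\sqrt{n(\Lambda^{2/3}n^\zeta)^{1-a}}+C\le C\Lambda^{1/2}n^\chi.\qedhere$$
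\end{proof}

Next we let the endpoints vary.

\begin{lemma}\label{lem-uniform}
Let $n\ge1$, $\lambda\ge1$, $\Lambda\ge\Lambda(n)$ and $\epsilon=1/(10\Lambda)$. There is a random variable $E\ge0$ with $\|E\|_p\le C\Lambda^{3/4}\lambda^{1/8}n^\chi$ such that
\begin{equation}\label{eq-uniform}
A(|x-y|+3\epsilon n)-E\le R(x,y)\le\sup_{s\le n}A(s)+E
\end{equation}
for all $x,y\in\T(n,\lambda n^\zeta)$ with $|x-y|\le n$.
\end{lemma}
\begin{proof}
Put $w=\lambda n^\zeta$ and $\tau=\epsilon^2/(10d\lambda)$. Consider the net
$$\mathcal N=(\tau n\Z\times\tau w\Z^{d-1})\cap\T(2n,3w).$$
The number $k$ of pairs of net points satisfies $k^{1/p}\le C\tau^{-2d/p}\le C\Lambda^{1/4}\lambda^{1/8}$. We introduce three error terms.

Let $E_1$ be the supremum of $|R|$ over pairs in $\T(2n,3w)$ at distance at most $3\epsilon n$. Each such pair lies in one of $C/\epsilon$ translates of $\T(3\epsilon n,3w)$. By \eqref{eq-H} and $\chi>1/2$,
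$$\|E_1\|_p\le C\epsilon^{-1/p}\Lambda(\lambda/\epsilon)^{1/8}(\epsilon n)^\chi\le C\Lambda^{3/4}\lambda^{1/8}n^\chi.$$

Let $E_2$ be the maximum of $|R(u,v)-A(|u-v|)|$ over $u,v\in\mathcal N$ with $|u-v|\le2n$. For distinct $u,v\in\mathcal N$, consider the copy of $J^*(2n,n^\zeta)$ whose tube has axis through $u,v$ and center $(u+v)/2$. Let $E_3$ be the maximum of these copies. Lemmas~\ref{lem-fixed} and \ref{lem-J} give
$$\|E_2\|_p+\|E_3\|_p\le Ck^{1/p}\Lambda^{1/2}n^\chi\le C\Lambda^{3/4}\lambda^{1/8}n^\chi.$$
Here pairs at distance less than $1$ are covered by \eqref{eq-small}.

We take $E=C(E_1+E_2+E_3+\Lambda^{1/2}n^\chi)$ with $C$ large, and we note that
\begin{equation}\label{eq-A-short}
A(s)\le C\Lambda^{1/2}n^\chi\quad\text{for }s\le6\epsilon n.
\end{equation}
Let $\ell=|x-y|$. If $\ell\le3\epsilon n$, then \eqref{eq-uniform} follows from $|R(x,y)|\le E_1$ and \eqref{eq-A-short}.

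Suppose $\ell>3\epsilon n$, and put $e=(y-x)/\ell$, so that $|e_\perp|\le2w/(3\epsilon n)$. The points $x\pm\epsilon ne$ and $y\mp\epsilon ne$ lie in $\T(2n,2w)$. Round them to points $x^\pm$ and $y^\pm$ of $\mathcal N$. Each rounding vector has length at most $\epsilon^2n/5$. Its component orthogonal to $e$ has length at most
$$\sqrt d\,\tau w+\tau n|e_\perp|\le\epsilon n^\zeta/5.$$
Thus $x^-,x,x^+,y^+,y,y^-$ appear in this order in the direction $e$, with gaps at least $\epsilon n/2$. All six points lie within $\epsilon n^\zeta/5$ of the line through $x,y$. Any three of them, taken in order, therefore have $\Delta\le Cn^\chi$ and $|J|\le E_3$; for the latter bound use the tube of the pair $x^-,y^-$. Moreover $|x-x^\pm|,|y-y^\pm|\le2\epsilon n$.

Applying \eqref{eq-triangle} twice for each line below, we get
\begin{align*}
R(x,y)&\le R(x^+,y^+)+2E_1+CE_3+Cn^\chi,\\
R(x^-,y^-)&\le R(x,y)+2E_1+CE_3+Cn^\chi.
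\end{align*}
Since $|x^+-y^+|\le n$, the first line gives the upper bound in \eqref{eq-uniform}. Also $\ell\le|x^--y^-|\le\ell+3\epsilon n$. Subadditivity of $A$ and \eqref{eq-A-short} then give
$$A(|x^--y^-|)\ge A(\ell+3\epsilon n)-C\Lambda^{1/2}n^\chi.$$
So the second line gives the lower bound in \eqref{eq-uniform}.
\end{proof}

It remains to improve the bound on the mean.

\begin{lemma}\label{lem-mean}
For all $m>0$ we have $A(m)\le C\Lambda(m)^{7/8}m^\chi$.
\end{lemma}
\begin{proof}
We may assume $m\ge2$. Put
$$\Lambda=\Lambda(m),\qquad\epsilon=\frac1{10\Lambda},\qquad n=\frac m{1+3\epsilon},\qquad w=\min(\Lambda n^\zeta,n),$$
and let $G=\{W_{2n}\le w\}$. By Lemmas~\ref{lem-fixed} and \ref{lem-geodesic}(i), $\P(G^c)\le C\max(\Lambda^{-2},n^{-2})$. Both $A(m)$ and $\|R(0,2ne_1)\|_2$ are at most $C\min(\Lambda n^\chi,n)$. Hence
\begin{equation}\label{eq-bad}
A(m)\P(G^c)+\E\big(|R(0,2ne_1)|;G^c\big)\le Cn^\chi.
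\end{equation}

On the geodesic from $0$ to $2ne_1$, let $z$ be the first point with $|z|=n$, and let $z'$ be the last point with $|z'-2ne_1|=n$. Then $D_{2n}\ge D(0,z)+D(z',2ne_1)$. On $G$, both $z$ and $z'$ are within $2w$ of $ne_1$. By \eqref{eq-move}, on $G$,
$$R(0,2ne_1)\ge R(0,z)+R(z',2ne_1)-4\gamma\mu J^*(3n,2w).$$
Apply Lemma~\ref{lem-uniform} with $\lambda=\Lambda$ to the tubes centered at $0$ and at $2ne_1$. Each of the two $R$ terms on the right is at least $A(m)$ minus an error of $L^p$ norm at most $C\Lambda^{7/8}n^\chi$. Also $\E J^*(3n,2w)\le C\Lambda^{1/2}n^\chi$. Taking expectations and using \eqref{eq-bad}, we obtain
$$A(2n)\ge2A(m)-C\Lambda^{7/8}n^\chi.$$

With $m'=2n\in[1.5m,2m]$, this implies
$$\frac{A(m)}m\le\frac{A(m')}{m'}+C\Lambda(m)^{7/8}m^{\chi-1}.$$
We iterate. The error terms decrease geometrically, because $\chi+\theta-1\le-a/3$. Since $A(s)/s\to0$, the lemma follows.
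\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-induction}]
For $n\le1$ use \eqref{eq-small}. For $n\ge1$ apply Lemma~\ref{lem-uniform} with $\Lambda=\Lambda(n)$. Since $A\ge0$, Lemma~\ref{lem-mean} gives
$$\|R^*(n,\lambda n^\zeta)\|_p\le\sup_{s\le n}A(s)+\|E\|_p\le C\Lambda(n)^{7/8}\lambda^{1/8}n^\chi.\qedhere$$
\end{proof}

Under iteration of Proposition~\ref{prop-induction}, the pair $(L,\theta)$ converges to $(C_0^8,0)$. Passing to the limit in \eqref{eq-H} for fixed $n$ and $\lambda$, we see that $\mathbf H(C_0^8,0)$ holds. As $p\ge16d$ was arbitrary, Lemma~\ref{lem-fixed} yields, for all $p$ and all $n\ge1$,
\begin{equation}\label{eq-upper}
\|R^*(n,n^\zeta)\|_p\le Cn^\chi,\qquad\|W_n\|_p\le Cn^\zeta.
\end{equation}

\section{Switching and the lower bounds}
\subsection{The gain from a choice of two routes}
Recall that $\delta=\alpha-a\le1/20$, and that $\delta=0$ when $\alpha<1$.

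\begin{lemma}\label{lem-gain}
For all large $n$ we have $A(n)\ge cn^{\chi-8\delta}$ and $\Var D_n\ge cn^{2\chi-16\delta}$.
\end{lemma}
\begin{proof}
Let $0<v\le1$ and $u=vn^\zeta$. Put $z^\pm=ne_1\pm ue_2$, $\ell=|z^\pm|$, and
$$X^\pm=D(0,z^\pm)+D(z^\pm,2ne_1),\qquad Y=X^+-X^-.$$
We have $D_{2n}\le\min(X^+,X^-)=\frac12(X^++X^-)-\frac12|Y|$. By subadditivity, $\E D_\ell\le\E D_n+Cu^2/n$. Therefore
\begin{equation}\label{eq-switch}
2A(n)\ge2A(n)-A(2n)\ge\tfrac12\E|Y|-Cv^2n^\chi.
\end{equation}
Note that $Y$ is a sum of four terms $\pm R$ and two terms $\pm\gamma\mu J$. So \eqref{eq-upper} and Lemma~\ref{lem-J} give $\|Y\|_2\le Cn^\chi$. We will bound $\E|Y|$ from below by correlating $Y$ with a Gaussian variable.

\medskip
\noindent{\bf Step 1: the test function.} Let $w=Bn^{\zeta+\delta}$, where $B\ge16$ is a constant to be chosen. Then $w^{1+\delta}=o(n)$. Until $B$ is fixed, constants do not depend on it. Let $\kappa^\pm$ be the uniform measure of total mass $4n$ on the cylinder
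$$\{-n\le x_1\le3n,\ |x_\perp\mp we_2|\le w/4\}.$$
Put $\kappa=\kappa^+-\kappa^-$ and $f=K*\kappa$. By Lemma~\ref{lem-energy}, $\Var h(\kappa)\le Cnw^{1-a}$. Since $|\kappa|(B(x,s))\le C\min(s,s^2/w)$, \eqref{eq-K} gives
\begin{equation}\label{eq-f-upper}
\|\nabla f\|_\infty\le Cw^{-a}.
\end{equation}
Next, let $x$ be within $w/4$ of $[0,\ell e_1]$, and write
$$\partial_2f(x)=\int K'(|x-y|)\frac{x_2-y_2}{|x-y|}\,\kappa(dy).$$
For large $n$ we have $K'(|x-y|)<0$ on both cylinders, so every $y$ contributes positively. Keeping only those $y$ with $|y_1-x_1|\le w$, we get
\begin{equation}\label{eq-f-lower}
\partial_2f(x)\ge cw^{-\alpha}.
\end{equation}

\medskip
\noindent{\bf Step 2: the covariance.} Let $O_s$ be rotation by angle $s$ in the $(x_1,x_2)$-plane. Then $z^\pm=O_{\pm\vartheta}\ell e_1$ with $u/(2n)\le\vartheta\le u/n$. Let $\pi$ be the geodesic from $0$ to $\ell e_1$, and let $g=x_1\partial_2f-x_2\partial_1f$. We use symmetry under $x_1\mapsto2n-x_1$, then Lemma~\ref{lem-gradient} and isotropy, to get
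\begin{align}
\Cov(Y,h(\kappa))&=2\gamma\,\E\int\big(f(O_\vartheta x)-f(O_{-\vartheta}x)\big)\,\sigma_\pi(dx)\notag\\
&=2\gamma\int_{-\vartheta}^\vartheta\E\int g(O_sx)\,\sigma_\pi(dx)\,ds.\label{eq-cov}
\end{align}

Let $G$ be the event that $W_\ell\le w/8$ and that the conclusion of Lemma~\ref{lem-geodesic}(ii) holds for $\pi$. On $G$, the curve $O_s\pi$ stays within $w/4$ of $[0,\ell e_1]$ for all $|s|\le\vartheta$. Along it, \eqref{eq-f-upper} and \eqref{eq-f-lower} give $g(x)\ge cw^{-\alpha}\max(x_1,0)-Cw^{1-a}$. On $G$ we also have $\sigma_\pi(\{x_1\ge2n/3\})\ge cn$ and $D_\ell\le Cn$. Since $w^{1+\delta}=o(n)$, on $G$,
$$\int g(O_sx)\,\sigma_\pi(dx)\ge cn^2w^{-\alpha}-Cnw^{1-a}\ge\tfrac c2n^2w^{-\alpha}.$$

By \eqref{eq-upper}, $\P(G^c)^{1/2}\le C(B^{-1}n^{-\delta}+n^{-1})$. Everywhere we have $|g(x)|\le Cw^{-a}|x|$, and $w^{-a}\le n^\delta w^{-\alpha}$. So the contribution of $G^c$ to the expectation in \eqref{eq-cov} is at most
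$$Cw^{-a}\|(\ell+W_\ell)D_\ell\|_2\,\P(G^c)^{1/2}\le Cn^2w^{-\alpha}(B^{-1}+o(1))$$
in absolute value. Fixing $B$ large, we conclude that $\Cov(Y,h(\kappa))\ge cunw^{-\alpha}$.

\medskip
\noindent{\bf Step 3: conclusion.} The Gaussian variable $Z=h(\kappa)/\sqrt{nw^{1-a}}$ has variance at most $C$. By Step 2,
$$\E YZ\ge cun^{1/2}w^{-(1+a)/2-\delta}\ge cvn^{\chi-2\delta}.$$
On the other hand, splitting according to whether $|Z|\le v^{-1/2}$,
$$\E YZ\le v^{-1/2}\E|Y|+\|Y\|_2\,\|Z\mathbf 1_{\{|Z|>v^{-1/2}\}}\|_2\le v^{-1/2}\E|Y|+Cv^2n^\chi.$$
Take $v=c_1n^{-4\delta}$ with $c_1$ small. Then $\E|Y|\ge cc_1^{3/2}n^{\chi-8\delta}$, whereas $v^2n^\chi=c_1^2n^{\chi-8\delta}$. The bound on $A(n)$ now follows from \eqref{eq-switch}.

Finally, $Y$ is a sum of four terms $\pm(D-\E D_\ell)$, in which each distance has the law of $D_\ell$. So $\E|Y|\le4\sqrt{\Var D_\ell}$. As $n$ varies, $\ell\in[n,2n]$ takes all large values, which proves the variance bound.
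\end{proof}

\subsection{The cost of confinement}
\begin{lemma}\label{lem-confinement}
For all large $n$ and all integers $2\le N\le\sqrt n$,
$$\P\big(W_n\le(n/N^2)^\zeta\big)\le Cn^{8\delta}N^{-(1-\zeta)}.$$
\end{lemma}
\begin{proof}
Put $\ell=n/N$, $m=n/N^2$ and $\ell'=\ell+2m\le2\ell$. Let $o_i=i\ell e_1$. For $0\le i<N$ define
$$p_i=o_i-me_1,\qquad q_i=o_{i+1}+me_1,\qquad S=\sum_{i=0}^{N-1}R(p_i,q_i).$$
Since $1-\chi=2(1-\zeta)$, Lemma~\ref{lem-gain} gives
\begin{equation}\label{eq-ES}
\E S=NA(\ell')\ge cN^{2(1-\zeta)}n^{\chi-8\delta}.
\end{equation}

We first show that $S$ is concentrated. Let $\pi_i$ be the geodesic from $p_i$ to $q_i$, and let $w_i$ be the larger of $(\ell')^\zeta$ and its maximal distance from $[p_i,q_i]$. Put $\nu_i=\sigma_{\pi_i}-\mu\mathcal L_{p_i,q_i}$. As $\ell\ge\sqrt n$, w.o.p.\ the conclusion of Lemma~\ref{lem-geodesic}(ii) holds for every $i$. On this event each $\nu_i$ has total variation at most $C\ell$, and a ball of radius $s$ meets at most $C(1+s/\ell)$ of their supports. So $\sum_i\nu_i$ is supported in $\T(4n,w)$ and satisfies \eqref{eq-conditions}, with
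$$M=C,\qquad w=\sum_iw_i\le2n,\qquad u=(\ell')^{\zeta(1-a)}.$$
By \eqref{eq-upper}, $\E w\le CN\ell^\zeta=CN^{1-\zeta}n^\zeta$. Lemmas~\ref{lem-energy} and \ref{lem-gradient} then give
\begin{equation}\label{eq-S-conc}
\|S-\E S\|_2\le CN^{(1-\zeta)/2}n^\chi.
\end{equation}

Now suppose that $W_n\le m^\zeta$. Let $z_0=0$ and $z_N=ne_1$. For $0<i<N$, let $z_i$ be the first point of the geodesic on $\{x_1=i\ell\}$. Then $|z_i-o_i|\le m^\zeta$, and the triangle inequality gives
\begin{equation}\label{eq-pin}
\sum_iD(p_i,q_i)\le D_n+\sum_i\big(D(p_i,z_i)+D(z_{i+1},q_i)\big).
\end{equation}
We have $|p_i-z_i|\le m+m^\chi$. By \eqref{eq-upper}, \eqref{eq-move} and Lemma~\ref{lem-J}, the difference
$$D(p_i,z_i)-\mu m-\gamma\mu I(p_i,o_i)$$
is bounded, uniformly over the possible positions of $z_i$, by a nonnegative variable of mean at most $Cm^\chi$. The same holds for $D(z_{i+1},q_i)-\mu m-\gamma\mu I(o_{i+1},q_i)$.

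The lengths and integrals along the axis on the two sides of \eqref{eq-pin} cancel exactly. So $S\le R(0,ne_1)+E$ on the event $\{W_n\le m^\zeta\}$, where $E\ge0$ satisfies
$$\E E\le CNm^\chi=CN^{1-2\chi}n^\chi\le Cn^\chi.$$
By Markov's inequality, \eqref{eq-upper}, \eqref{eq-ES} and \eqref{eq-S-conc},
$$\P(W_n\le m^\zeta)\le\frac{\E|S-\E S|+\E|R(0,ne_1)|+\E E}{\E S}\le Cn^{8\delta}N^{-(1-\zeta)}.\qedhere$$
\end{proof}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem~\ref{thm-main}]
Here $a=\alpha$ and $\delta=0$. The upper bounds in (a) and (b) are \eqref{eq-upper}. The lower bound in (b) is Lemma~\ref{lem-gain}. For the lower bound in (a), apply Lemma~\ref{lem-confinement} with $N$ fixed, and then let $N\to\infty$.

For (c), write $D_n-\mu n=\gamma\mu I(0,ne_1)+R(0,ne_1)$. The variable $I(0,ne_1)$ is centered Gaussian, with variance
$$2\int_0^n(n-t)K(t)\,dt\sim\frac{2n^{2-\alpha}}{(1-\alpha)(2-\alpha)}.$$
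The remainder is $O(n^\chi)$ in every $L^p$, and $\chi<1-\alpha/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-gff}]
Here $a=1-\delta$, and $\delta>0$ may be taken arbitrarily small. As $\delta\downarrow0$, we have $\zeta\downarrow3/4$ and $\chi\downarrow1/2$. The upper bounds on $W_n$ and $A(n)$ follow from \eqref{eq-upper}. So does the upper bound on $\Var D_n$, because $\Var I(0,ne_1)=O(n\log n)$. Lemma~\ref{lem-gain} gives the lower bounds on $A(n)$ and $\Var D_n$.

Finally, for $0<\epsilon<1$, apply Lemma~\ref{lem-confinement} with $N=\lfloor n^{\epsilon/2}\rfloor$ and $\delta<\epsilon/100$. Since $(n/N^2)^\zeta\ge n^{3/4-\epsilon}$ and $1-\zeta\ge0.24$, we get $\P(W_n\le n^{3/4-\epsilon})\to0$.
\end{proof}

\end{document}
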